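\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem*{problem}{Problem}
\newtheorem*{obs}{Observation}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Logarithmically many symbols avoid any avoidable pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thue, avoidable pattern, avoidability index, Zimin word}

\begin{abstract}
A pattern is \emph{avoidable} if some infinite word over a finite alphabet has no block obtained from the pattern by substituting nonempty words for its variables. The least size of such an alphabet is the \emph{index} of the pattern. Thue's theorem says that the index of $xx$ is $3$. How large can the index of an avoidable pattern with $n$ variables be? A linear upper bound has been known since the work of Baker, McNulty and Taylor from 1989, and it was shown only recently that no constant bound exists. We prove that the answer is
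\[
\log_2 n+\log_2\log_2 n+O(1).
\]
The upper bound is non-constructive. We hide a random string in a rigid word and show that an occurrence of an avoidable pattern would compress this string. For the lower bound we construct an avoidable pattern of length $O(2^k/k)$ that occurs in every infinite word over $k$ symbols. We also determine, up to an additive constant, how many symbols may be needed to avoid $s$ such patterns simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{pattern} is a nonempty finite word whose symbols are called \emph{variables}. A pattern $p$ \emph{occurs} in a word $w$ if one can substitute nonempty words for the variables so that $p$ becomes a \emph{block} of $w$, that is, a string of consecutive terms. Otherwise $w$ \emph{avoids} $p$. For instance, $xyxy$ occurs in $3121121$ with $x=12$ and $y=1$. A pattern is \emph{avoidable} if some infinite word over a finite alphabet avoids it, and its \emph{index} is the least size of such an alphabet. The pattern $xyx$ is not avoidable. The words avoiding $xx$ are the nonrepetitive sequences, so by the theorem of Thue \cite{Thu06} this pattern has index $3$.

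Bean, Ehrenfeucht and McNulty \cite{BEM79} and Zimin \cite{Zim84} characterized the avoidable patterns, and thereby found all cases in which an analogue of Thue's theorem holds. It remained to find out what takes the place of the number $3$. Let $\mu(n)$ be the largest index of an avoidable pattern with at most $n$ variables. The following problem goes back to Baker, McNulty and Taylor \cite{BMT89} (see also \cite{Cas02,Cur05}).

\begin{problem}
How fast does $\mu(n)$ grow?
\end{problem}

It was proved in \cite{BMT89} that $\mu(n)=O(n)$, and Mel'nichuk \cite{Mel} obtained $\mu(n)\leq 2n+4$. The constant has been improved further (see \cite{Sap14}), but all upper bounds known to us are linear. In the other direction, a pattern of index $4$ was found in \cite{BMT89} and one of index $5$ by Clark \cite{Cla01}. For a long time it was a major open question whether $\mu$ is bounded (see \cite{GORS18}). The recent preprint \cite{Ind26} shows that it is not, and that in fact every integer greater than one is an index. By another recent preprint \cite{Und26}, it is undecidable whether a given pattern has index $2$.

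In this paper we solve the problem up to an additive constant. All logarithms are binary. We prove (Theorem~\ref{thm:growth}) that for all sufficiently large $n$
\[
\log n+\log\log n-15\;\leq\;\mu(n)\;\leq\;\log n+\log\log n+14 .
\]
Equivalently, the least number of variables in an avoidable pattern that cannot be avoided over $k$ symbols is $\Theta(2^k/k)$. The same holds for the least length of such a pattern.

There is a reason why the earlier upper bounds are linear. They come from a single word, generated by a substitution, that avoids all avoidable patterns with $n$ variables at once. Such a word needs more than $n$ symbols, since otherwise its own long blocks would be avoidable patterns with at most $n$ variables. A better bound therefore requires a word that depends on the pattern. We choose it at random.

Our model is the work of Grytczuk, Kozik and Micek \cite{GKM13}. They adapted Moser's compression argument \cite{MT10} to nonrepetitive sequences and showed that it succeeds in settings, such as lists and games, where substitutions seem to be of no help. (Their conjecture on lists of size $3$ has now been proved by Rosenfeld \cite{Ros26}.) Counting arguments of this kind were later applied to patterns in which every variable is repeated \cite{OP14,Och16}. For a general avoidable pattern we combine counting with structure. Our word has a rigid skeleton, which accounts for almost all of its symbols, and it carries a string of random bits. An occurrence of the pattern either gives a short description of many of these bits, or it can be transferred to the Zimin word, in which case the pattern is unavoidable (Theorem~\ref{thm:upper}). The transfer develops a classical idea of \cite{BEM79,Zim84,BMT89}: a few variables cannot disturb all positions in a long period.

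For the lower bound (Theorem~\ref{thm:lower}) we show that every infinite word over $k$ symbols has a block that can be cut into $O(2^k/k)$ pieces, each of which appears in this block twice. The count resembles the one behind the parsing of Lempel and Ziv \cite{LZ76}. We then express the existence of such a block by a single short pattern. This gives another proof that $\mu$ is unbounded. That fact belongs to \cite{Ind26}, and what we claim as new here is the sharp size of the pattern.

Section~\ref{sec:prelim} recalls formulas and the Zimin word. Sections~\ref{sec:upper} and~\ref{sec:lower} contain the upper and the lower bound. In Section~\ref{sec:growth} we put them together and extend the result to families of patterns.

\section{Preliminaries}\label{sec:prelim}

It is convenient to work with Cassaigne's formulas \cite{Cas02}. A \emph{formula} $F$ is a finite nonempty set of patterns, called \emph{fragments}, which may share variables. An \emph{occurrence} of $F$ in $w$ is a substitution $\varphi$ of nonempty words for the variables that turns every fragment into a block of $w$. Avoidability and index are defined as before. A pattern is a formula with one fragment.

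An infinite word is \emph{recurrent} if each of its blocks appears infinitely often. We use the standard fact that for every infinite word $w$ over a finite alphabet there is a recurrent word all of whose blocks are blocks of $w$. So a formula that occurs in all recurrent words over $k$ symbols occurs in all infinite words over $k$ symbols.

Given $F$, write its fragments one after another, separated by distinct new variables. The resulting pattern occurs in a recurrent word if and only if $F$ does. Hence it is avoidable over the same alphabets as $F$.

Let $\nu(i)$ be the exponent of the largest power of $2$ dividing $i$. The \emph{Zimin word} is the following word over the infinite alphabet $\{0,1,2,\ldots\}$:
\[
Z=\nu(1)\,\nu(2)\,\nu(3)\ldots=010201030102010\ldots
\]
It has three simple properties.
\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item\label{Z1} The largest symbol of a nonempty block of $Z$ appears in this block only once.
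\item\label{Z2} If a block contains a symbol greater than or equal to $r$, then all its appearances in $Z$ start at positions congruent modulo $2^r$.
\item\label{Z3} If $\nu(i)<r$ and $i'\equiv i \pmod{2^r}$, then $\nu(i')=\nu(i)$.
\end{enumerate}
The first holds because there is a multiple of $2^{r+1}$ between any two odd multiples of $2^r$. The other two are immediate.

\begin{obs}[Zimin \cite{Zim84}]
A formula that occurs in $Z$ is not avoidable.
\end{obs}

Indeed, such a formula occurs in one of the prefixes $Z_1=0$, $Z_{r+1}=Z_r\,r\,Z_r$. Each $Z_r$, regarded as a pattern, occurs in every recurrent word: if $U$ is an image of $Z_r$, then recurrence gives a block $UVU$ with $V$ nonempty, which is an image of $Z_{r+1}$.

The converse of the Observation is the harder half of Zimin's theorem. It is contained in Theorem~\ref{thm:upper} below, so we do not need to assume it.

\section{The random word}\label{sec:upper}

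\begin{theorem}\label{thm:upper}
Let $n\geq2$, and let $F_1,\ldots,F_s$ be formulas with at most $n$ variables each, none of which occurs in $Z$. Then there is an infinite word over at most $\log(n\log n+\log s)+14$ symbols that avoids all of them.
\end{theorem}

\begin{proof}
Put
\[
t=n\log n+\log s,\qquad d=\lceil\log t\rceil+10,\qquad D=2^d,\qquad m=D^3,\qquad b=9d .
\]
Then $t\geq n$, $d\geq 11$ and $D\geq1024t$. Moreover
\[
nd\leq 11n+n\log n+n\log(t/n)\leq 13t .
\]
We shall use the following three inequalities:
\begin{equation}\label{eq:param}
2b<D,\qquad 2nbD<m,\qquad s\,m^{9n}\,2^{-D/2}<\tfrac12 .
\end{equation}
The first follows from $d\geq11$, and the second from the first and $n\leq D$. The logarithm of the left side of the third is $\log s+27nd-D/2\leq -160t$.

Let $c=(c_0,\ldots,c_{m-1})$ be a binary string, with indices read modulo $m$. We define a word $w=w_1w_2\ldots$ in which every symbol is a pair consisting of a \emph{level} and a \emph{bit}. For $i=2^{e}(2j+1)$ let
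\[
w_i=\begin{cases}
(0,c_j)&\text{if } e=0,\\
(e,0)&\text{if } 0<e<d,\\
(d,c_j)&\text{if } e\geq d.
\end{cases}
\]
This word uses at most $d+3\leq\log t+14$ symbols. The level of $w_i$ is $\min(\nu(i),d)$ and depends only on $i$ modulo $D$. For odd $i$ the bit of $w_i$ depends only on $i$ modulo $2m$. We will show that for a suitable $c$ the word $w$ avoids $F_1,\ldots,F_s$.

First we describe the short records with which an occurrence might compress $c$. Let $F$ be one of our formulas, with its fragments listed in a fixed order. A \emph{sketch} of $F$ consists of a residue $\rho$ modulo $2m$ and, for each variable, one of the following:
\begin{enumerate}[label=$*$]
\item a nonempty binary word of length less than $2b$, in which case the variable is \emph{short};
\item two residues modulo $2m$, its \emph{start} and its \emph{end}, in which case the variable is \emph{long}.
\end{enumerate}
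Since $2^{2b}=m^6$, the number of sketches of $F$ is at most $2m(m^6+4m^2)^n\leq m^{9n}$. Note that this bound does not depend on the number or the length of the fragments.

A sketch \emph{writes} bits on residues modulo $2m$ according to two rules.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{rule1} In every fragment that contains a long variable, take every maximal run of short variables and concatenate their binary words. Write the result on consecutive residues, beginning just after the end of the long variable that precedes the run. If the run opens the fragment, write it so that it finishes just before the start of the long variable that follows.
\item\label{rule2} Suppose that some fragment consists of short variables only, and that the concatenation of their binary words has length at least $D$. Take the first such fragment and write this concatenation on consecutive residues, beginning at $\rho$.
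\end{enumerate}
A residue may receive several bits, or none. We say that the sketch \emph{compresses} $c$ if at least $D/2$ odd residues receive a bit, and every bit written on an odd residue $2j+1$ is equal to $c_j$.

\begin{claim}\label{cl:choice}
There is a string $c$ such that the $m$ words $c_jc_{j+1}\ldots c_{j+b-1}$, $0\leq j<m$, are distinct, and no sketch of any of $F_1,\ldots,F_s$ compresses $c$.
\end{claim}

\begin{proof}
Choose $c$ uniformly at random. What a sketch writes does not depend on $c$, so a fixed sketch compresses $c$ with probability at most $2^{-D/2}$. By \eqref{eq:param}, the probability that some sketch does so is less than $1/2$.

Now fix $j$ and $\delta\not\equiv0\pmod m$. Consider the $b$ equations $c_x=c_{x+\delta}$, where $x$ ranges over $J=\{j,\ldots,j+b-1\}$. View them as edges of a multigraph on the residues modulo $m$. A cycle in this multigraph would give a whole coset of the subgroup generated by $\delta$ inside $J$. This is impossible, because the subgroup contains $m/2$ and $b\leq m/2$. So the edges form a forest, and all the equations hold with probability $2^{-b}=m^{-3}$. Hence two of the $m$ words coincide with probability less than $1/m$. The two probabilities add up to less than $1$.
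\end{proof}

From now on $c$ is as in Claim~\ref{cl:choice}. The next claim says that a block of length at least $2b$ knows its position modulo a number much larger than its length.

\begin{claim}\label{cl:sync}
For every $\ell\geq2b$ there is a power of two $M(\ell)$ such that
\[
M(\ell)\geq 2m,\qquad M(\ell)\geq \frac{m\ell}{bD},
\]
and any two equal blocks of $w$ of length $\ell$ start at positions congruent modulo $M(\ell)$.
\end{claim}

\begin{proof}
Let the blocks start at $i$ and $i'$. Suppose that $e=0$ or $e\geq d$, that $\ell\geq 2^{e+1}b$, and that $i\equiv i'\pmod{2^{e+1}}$. The first block contains $b$ successive odd multiples of $2^e$, and they carry the bits $c_j,\ldots,c_{j+b-1}$ for some $j$. The corresponding positions of the second block carry $c_{j'},\ldots,c_{j'+b-1}$, where $j'=j+(i'-i)/2^{e+1}$. By Claim~\ref{cl:choice} we have $j\equiv j'\pmod m$, that is,
\begin{equation}\label{eq:step}
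i\equiv i'\pmod{2^{e+1}m}.
\end{equation}

The level of a symbol shows the parity of its position. So \eqref{eq:step} holds for $e=0$, and if $\ell<2bD$ we can take $M(\ell)=2m$. Otherwise, since $2^{d+1}$ divides $2m$, we obtain \eqref{eq:step} for $e=d$. Then we obtain it for $e=d+1,d+2,\ldots$ in turn, as long as $\ell\geq2^{e+1}b$. For the last such $e$ we take $M(\ell)=2^{e+1}m$, which exceeds $m\ell/(2b)$.
\end{proof}

Suppose now that one of our formulas, say $F$, has an occurrence $\varphi$ in $w$. We are going to construct an occurrence of $F$ in $Z$, which will be a contradiction. For every fragment, fix one place where its image appears in $w$.

We associate a sketch with $\varphi$. A variable $X$ is short if $|\varphi(X)|<2b$, and then its binary word is the sequence of bits of $\varphi(X)$. The other variables are long. The start and the end of a long variable $X$ are the residues modulo $2m$ of the first and the last position of $\varphi(X)$ in $w$. By Claim~\ref{cl:sync}, they are the same for all appearances of $\varphi(X)$. If rule~\ref{rule2} applies to some fragment, we let $\rho$ be the residue at which its image begins. Otherwise $\rho=0$.

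Every bit that this sketch writes on an odd residue is the true bit of $w$ at that residue. Since the sketch does not compress $c$, fewer than $D/2$ odd residues modulo $2m$ receive a bit. In particular rule~\ref{rule2} does not apply. Also, $D$ divides $2m$ and there are $D/2$ odd residues modulo $D$, so one of them is missed altogether. Thus there is an odd number $r$ with $0<r<D$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{pa} The image of a fragment with no long variable is shorter than $D$.
\item\label{pb} In the image of a fragment with a long variable, at its fixed place, no short variable occupies a position congruent to $r$ modulo $D$.
\end{enumerate}
We call the position $gD+r$ the $g$th \emph{gap} ($g\geq0$). The idea is to map $w$ to $Z$ by keeping only the levels, and to insert the missing large symbols of $Z$ at the gaps, where the short variables do not see them.

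Let $\sigma$ be a positive integer, to be chosen in a moment. For $i\geq0$ put
\[
f(i)=i+D\Bigl\lfloor\frac{i-r}{D}\Bigr\rfloor+2D\sigma .
\]
This function is positive and increasing. For $i\geq1$ let $\omega_i$ be the block of $Z$ on the positions $f(i-1)+1,\ldots,f(i)$. Then every product $\omega_i\omega_{i+1}\ldots\omega_{i'}$ is a block of $Z$.

If $i$ is not a gap, then $\omega_i$ is the single symbol $\nu(f(i))$, and this symbol is the level of $w_i$. Indeed, $f(i)\equiv i\pmod D$, and $f(qD)=(2q+2\sigma-1)D$ is an odd multiple of $D$. If $i$ is the $g$th gap, then $\omega_i$ runs from position $2(g+\sigma)D-D+r$ to position $2(g+\sigma)D+r$, so
\begin{equation}\label{eq:gap}
\omega_i=\nu(r)\ldots\nu(D-1)\;\bigl(d+1+\nu(g+\sigma)\bigr)\;\nu(1)\ldots\nu(r).
\end{equation}

\begin{claim}\label{cl:shift}
One can choose $\sigma$ so that, for every long variable $X$, the word $\omega_i\ldots\omega_{i'}$ is the same for all intervals $[i,i']$ on which $\varphi(X)$ appears in $w$.
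\end{claim}

\begin{proof}
For each long $X$ fix one such interval $I_X$. Let $\ell$ be its length and $M=M(\ell)$. Call $\sigma$ \emph{bad} for $X$ if $M/D$ divides $g+\sigma$ for some gap $gD+r$ in $I_X$. There are at most $\ell/D+1$ gaps in $I_X$. So by Claim~\ref{cl:sync} and \eqref{eq:param}, the set of bad values has density at most
\[
\frac{\ell+D}{M}\leq\frac{bD}{m}+\frac{D}{2m}<\frac{2bD}{m}<\frac1n .
\]
Hence some $\sigma$ is bad for no variable.

Any other appearance of $\varphi(X)$ is obtained from $I_X$ by a shift by a multiple of $M$. Such a shift preserves levels, and takes the $g$th gap to the $g'$th gap with $g'\equiv g\pmod{M/D}$. As $M/D$ is a power of two that does not divide $g+\sigma$, property~\ref{Z3} gives $\nu(g'+\sigma)=\nu(g+\sigma)$. The claim now follows from \eqref{eq:gap}.
\end{proof}

For a long variable $X$ let $\psi(X)$ be the word from Claim~\ref{cl:shift}. For a short variable $X$ let $\psi(X)$ be the sequence of levels of $\varphi(X)$. We check that $\psi$ turns every fragment into a block of $Z$.

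Suppose that the fragment contains a long variable and that its $\varphi$-image is placed on $[i,i']$. By \ref{pb}, its $\psi$-image is $\omega_i\ldots\omega_{i'}$, which is a block of $Z$.

Suppose that the fragment has only short variables. By \ref{pa}, its $\psi$-image is the sequence of levels on an interval of length less than $D$. This interval contains at most one multiple of $D$. Shifting it by $D$ if necessary, which does not change the levels, we may assume that it contains no multiple of $2D$. On such an interval the levels agree with $Z$.

So $\psi$ is an occurrence of $F$ in $Z$, contrary to the assumption.
\end{proof}

\section{The hard pattern}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every sufficiently large $k$ there is an avoidable pattern of length at most $18000\cdot2^k/k$ that occurs in every infinite word over $k$ symbols.
\end{theorem}

\begin{proof}
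The \emph{interior} of a word is what remains after deleting its first and last terms. A nonempty word is \emph{saturated} if each of its symbols appears at least twice in its interior. A word is \emph{sparse} if none of its blocks is saturated. The first claim refines the classical fact that a word of length $2^k$ over $k$ symbols has a block in which no symbol appears exactly once \cite{BEM79,Cas02}.

\begin{claim}\label{cl:sparse}
Over an alphabet of size $h$, every sparse word has length at most $3(2^h-1)$, and there are at most $2^{6\cdot2^h}$ sparse words.
\end{claim}

\begin{proof}
Let $v$ be a sparse word over an alphabet $\Gamma$ of size $h\geq1$. Since $v$ is not saturated, some $\gamma\in\Gamma$ appears at most once in its interior. Therefore
\begin{equation}\label{eq:split}
v=\alpha\,v_1\,\beta\,v_2\,\alpha',
\end{equation}
where each of $\alpha,\alpha'$ is a single symbol or empty, $\beta$ is $\gamma$ or empty, and $v_1,v_2$ are sparse words over $\Gamma\setminus\{\gamma\}$. The bound on the length follows by induction. If $S_h$ denotes the number of sparse words, then $S_0=1$ and
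\[
S_h\leq 2h(h+1)^2S_{h-1}^2\leq 8^hS_{h-1}^2 .
\]
Hence $2^{-h}\log S_h\leq\sum_{j\geq1}3j2^{-j}=6$.
\end{proof}

Put $N=\lfloor100\cdot2^k/k\rfloor$.

\begin{claim}\label{cl:pieces}
If $k$ is large, then every infinite word over $k$ symbols has a block $y=y_1y_2\ldots y_q$, with $2\leq q\leq N$, such that every $y_j$ is nonempty and appears at two different places in the interior of $y$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:sparse} the infinite word has saturated blocks. Let $y$ be a shortest one. Its interior is sparse.

Choose $h$ with $k/24<2^h\leq k/12$. Apply \eqref{eq:split} to the interior of $y$, then to $v_1$ and $v_2$, and so on, for $k-h$ rounds. This cuts the interior into at most $3\cdot2^{k-h}$ single symbols and at most $2^{k-h}$ nonempty \emph{chunks}, where every chunk is a sparse word over some $h$ of the $k$ symbols. By Claim~\ref{cl:sparse}, a chunk has length at most $k$, and the number of distinct words that can be chunks is at most $k^h2^{6\cdot2^h}\leq k^h2^{k/2}$.

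Keep every chunk that is equal to another chunk, and cut each of the remaining chunks into single symbols. Add the first and the last term of $y$ as two more pieces. A chunk that was kept appears twice in the interior of $y$. So does every single symbol, because $y$ is saturated. The number of pieces is at least $2$, and for large $k$ it is at most
\[
2+4\cdot2^{k-h}+k^{h+1}2^{k/2}\leq 2+96\cdot\frac{2^k}{k}+k^{\log k}\,2^{k/2}\leq N .\qedhere
\]
\end{proof}

We now express the conclusion of Claim~\ref{cl:pieces} by word equations. All unknowns stand for nonempty words. The number $q$ is not known in advance, so we cover $y$ by a chain of $N$ overlapping pairs of pieces, in which a pair may be repeated. The equations are
\begin{align}
U_1\,Y\,V_N&=U_j\,x_j\,x'_j\,V_j &&(1\leq j\leq N),\label{eq:place}\\
U_j\,x_j\,x'_j&=U_{j+1}\,O_j &&(1\leq j<N),\label{eq:chain}
\end{align}
and, for each of the $2N$ unknowns $x\in\{x_1,x_1',\ldots,x_N,x_N'\}$,
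\begin{equation}\label{eq:twice}
Y=A_x\,x\,B_x,\qquad Y=A_x\,C_x\,x\,B'_x .
\end{equation}
There are fewer than $6N$ equations, and every side has length at most $4$. We say that the system is \emph{solvable in} a word $w$ if it has a solution in which every side of every equation becomes a block of $w$.

\begin{claim}\label{cl:system}
The system is solvable in every recurrent word over $k$ symbols, but it is not solvable in $Z$.
\end{claim}

\begin{proof}
In a recurrent word take $y=y_1\ldots y_q$ from Claim~\ref{cl:pieces}, and symbols $\alpha,\alpha'$ such that $\alpha y\alpha'$ is a block. Set $Y=y$. For $1\leq j\leq N$ let $i=\min(j,q-1)$ and set
\[
U_j=\alpha y_1\ldots y_{i-1},\qquad x_j=y_i,\qquad x_j'=y_{i+1},\qquad V_j=y_{i+2}\ldots y_q\alpha' .
\]
Then $U_1=\alpha$ and $V_N=\alpha'$, so \eqref{eq:place} holds. Equation \eqref{eq:chain} holds with $O_j=x_j'$ if $j<q-1$, and with $O_j=x_jx_j'$ otherwise. The two places at which a piece appears in the interior of $y$ give nonempty words satisfying \eqref{eq:twice}. All sides are blocks of $\alpha y\alpha'$.

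Suppose that the system is solvable in $Z$. By \eqref{eq:place}, each pair $x_jx_j'$ occupies an interval $I_j$ of the word $U_1YV_N$, namely the one that follows the prefix $U_j$. The interval $I_1$ begins where $Y$ begins, and $I_N$ ends where $Y$ ends. By \eqref{eq:chain}, the interval $I_{j+1}$ begins no later than the last position of $I_j$. So these intervals cover $Y$: any position of $Y$ lies in the first interval that does not end before it. In particular, the largest symbol of $Y$ appears in some $x\in\{x_j,x_j'\}$. By \eqref{eq:twice} this symbol appears in $Y$ at two different positions. As $Y$ is a block of $Z$, this contradicts~\ref{Z1}.
\end{proof}

It remains to replace the equations by fragments.

\begin{claim}\label{cl:equal}
Let $u,v,g,g'$ be nonempty words. If $u\,g\,u\,g'\,u$ and $v\,g\,v\,g'\,v$ are both blocks of $Z$, then $u=v$.
\end{claim}

\begin{proof}
By \ref{Z1}, the largest symbol of $ugu$ does not appear in $u$. So $g$ contains a symbol larger than all symbols of $u$. The same holds with $v$ in place of $u$, and with $g'$ in place of $g$. Choose $r$ so that the largest symbol of $uv$ is $r-1$. Then both $g$ and $g'$ contain a symbol that is at least $r$.

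Compare the blocks $gug'$ and $gvg'$. By \ref{Z2} applied to $g$, the words $u$ and $v$ start in them at positions congruent modulo $2^r$. By \ref{Z2} applied to $g'$, we get $|u|\equiv|v|\pmod{2^r}$. Neither $u$ nor $v$ covers a multiple of $2^r$, so both are shorter than $2^r$, and thus $|u|=|v|$. Now \ref{Z3} gives $u=v$.
\end{proof}

For every equation $E=E'$ of the system take two new variables $G,G'$ and form the fragments
\[
E\,G\,E\,G'\,E\qquad\text{and}\qquad E'\,G\,E'\,G'\,E' .
\]
Let $F$ be the formula consisting of all these fragments.

Consider a recurrent word over $k$ symbols and a solution given by Claim~\ref{cl:system}. Both sides of an equation become the same block $u$, and by recurrence there is a block $ugug'u$ with $g,g'$ nonempty. So $F$ occurs in every recurrent word over $k$ symbols, and hence in every infinite one.

On the other hand, by Claim~\ref{cl:equal} an occurrence of $F$ in $Z$ would make the system solvable in $Z$. So $F$ does not occur in $Z$, and it is avoidable by Theorem~\ref{thm:upper}.

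Finally, $F$ has fewer than $12N$ fragments, each of length at most $14$. Joining them as in Section~\ref{sec:prelim} gives the required pattern, of length at most $180N$.
\end{proof}

\section{The growth of the index}\label{sec:growth}

\begin{theorem}\label{thm:growth}
For all sufficiently large $n$,
\[
\log n+\log\log n-15\leq\mu(n)\leq\log n+\log\log n+14 .
\]
The upper bound holds for every $n\geq2$, and the lower bound is witnessed by a pattern of length at most $n$.
\end{theorem}

\begin{proof}
By the Observation, an avoidable pattern does not occur in $Z$. So the upper bound is Theorem~\ref{thm:upper} with $s=1$.

For the lower bound let $k=\lfloor\log n+\log\log n\rfloor-15$. For large $n$ we have
\[
18000\cdot\frac{2^k}{k}\leq\frac{18000}{2^{15}}\cdot\frac{n\log n}{k}\leq n .
\]
The pattern from Theorem~\ref{thm:lower} then has length at most $n$, hence at most $n$ variables, and its index is at least $k+1$.
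\end{proof}

The same arguments show how the answer passes from logarithmic to linear as more patterns are forbidden. Let $\mu(n,s)$ be the least $k$ such that any $s$ avoidable patterns, with at most $n$ variables each, are simultaneously avoided by an infinite word over $k$ symbols.

\begin{theorem}\label{thm:families}
Uniformly in $n\geq2$ and $s\geq1$,
\[
\mu(n,s)=\min\bigl\{n,\ \log(n\log n+\log s)\bigr\}+O(1).
\]
\end{theorem}

\begin{proof}
Let $\mathcal P_h$ be the set of nonempty words over $h$ fixed variables that have no saturated proper block. Deleting the last term of such a word leaves a sparse word, so $|\mathcal P_h|\leq h2^{6\cdot2^h}\leq2^{7\cdot2^h}$ by Claim~\ref{cl:sparse}. In a saturated pattern every variable appears at least twice. By \ref{Z1} such a pattern does not occur in $Z$, so it is avoidable by Theorem~\ref{thm:upper}.

Theorem~\ref{thm:upper} gives $\mu(n,s)\leq\log(n\log n+\log s)+14$. Moreover, after renaming its variables, every avoidable pattern with at most $n$ variables has an avoidable block in $\mathcal P_n$. This is a shortest saturated block if there is one, and the pattern itself otherwise. Applying Theorem~\ref{thm:upper} to the avoidable members of $\mathcal P_n$ gives $\mu(n,s)\leq n+O(1)$.

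Conversely, $\mu(n,s)\geq\mu(n)\geq\log(n\log n)-O(1)$. Also, every infinite word over $h$ symbols contains a shortest saturated block, which is a member of $\mathcal P_h$ up to renaming. So $\mu(n,s)>h$ whenever $h\leq n$ and $7\cdot2^h\leq\log s$. These two bounds together give the required lower bound.
\end{proof}

\section{Final remarks}

Theorem~\ref{thm:upper} is stated for formulas, so in the upper bound on the index only the variables that appear in the pattern more than once need to be counted. The proof also shows that almost every string $c$ works. This string has length polynomial in $n$ when $s=1$, and it determines the whole infinite word. Thus a word avoiding a given avoidable pattern over $\log n+\log\log n+14$ symbols can be produced with high probability from the number $n$ alone.

Up to renaming there are at most $n^{n+1}$ patterns of length at most $n$. Hence a single word over $\log n+\log\log n+O(1)$ symbols avoids all the avoidable ones among them, and by Theorem~\ref{thm:growth} this is optimal up to the constant.

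One of the original motivations for avoidable patterns was the Burnside problem for varieties of semigroups (see \cite{Sap14}). There is an infinite $k$-generated semigroup with zero satisfying the identity $p=0$ exactly when $p$ is avoidable over $k$ symbols. In this language, if an identity $p=0$ in $n$ variables admits an infinite finitely generated semigroup, then it admits one with $\log n+\log\log n+O(1)$ generators, and in general no fewer will do.

We have made no attempt to optimize the additive constants, and for small $n$ the linear bounds remain better. Let $n_k$ be the least number of variables in an avoidable pattern of index greater than $k$. By Theorem~\ref{thm:growth}, the ratio $kn_k/2^k$ stays between two positive constants. Does it converge?

\end{document}
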